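\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{defn}[equation]{Definition}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\wt}{wt}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\A{\mathbb A}
\def\Q{\mathbb Q}\def\C{\mathbb C}
\def\cA{\mathcal A}\def\cT{\mathcal T}\def\fB{\mathfrak B}
\def\fg{\mathfrak g}\def\fk{\mathfrak k}\def\fp{\mathfrak p}
\def\fq{\mathfrak q}\def\fl{\mathfrak l}\def\fu{\mathfrak u}
\def\fm{\mathfrak m}\def\fn{\mathfrak n}\def\fh{\mathfrak h}
\def\fs{\mathfrak s}\def\fc{\mathfrak c}\def\fd{\mathfrak d}
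\def\<{\langle}\def\>{\rangle}

\title[Galois conjugates of cusp forms]{On the cuspidality of Galois conjugates of cohomological automorphic forms of classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a unitary, symplectic, odd special orthogonal or odd general spin group over an arbitrary number field. We prove that every ${\rm Aut}(\C)$-conjugate of the finite part of a cohomological cuspidal automorphic representation of $G$ is again the finite part of such a representation. There is no assumption of regularity, temperedness or genericity. For unitary and symplectic groups we show that the multiplicity in each degree of cuspidal cohomology is preserved. The proof does not use the trace formula. It counts residual representations by means of characteristic classes and constant terms.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
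\tableofcontents

\section{Introduction and statements of results}

Let $G$ be a connected reductive group over a number field $F$, and let $\Pi$ be a cuspidal automorphic representation of $G(\A)$ which is cohomological with respect to an algebraic representation $E_\mu$. For $\sigma\in\Aut(\C)$, the twist ${}^\sigma\Pi_f$ is the finite part of a square-integrable automorphic representation, cf.\ Gan--Raghuram \cite[Prop.\ 2.4]{GaR}. A basic question in the arithmetic of automorphic forms is whether this representation can be taken to be cuspidal.

For $GL_n$ this is a theorem of Clozel \cite[Thm.\ 3.13]{Clo}, later extended to all cuspidal supports by Franke \cite{Fra} and Franke--Schwermer \cite{FS}. Grobner--Raghuram \cite{GR} proved it for $GL_m$ over a division algebra, provided that $\mu$ is regular or that the Jacquet--Langlands transfer of $\Pi$ is cuspidal. Their argument for regular $\mu$ rests on the temperedness of $\Pi_\infty$ and applies to any group. Gan--Raghuram \cite{GaR} treat certain representations of classical groups by means of Arthur's classification, and Januszewski \cite{Jan} has made a general conjecture which also prescribes the archimedean component. Clozel--Kret \cite{CK} and Clozel--Kret--Ta\"ibi \cite{CKT} study the conjugates of particular residual representations of classical groups, in connection with the vanishing of central $L$-values.

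Outside the inner forms of $GL_n$ there is a new obstacle: cuspidality is not a property of $\Pi_f$. For example, on $SO_5$ over a real quadratic field, a residual and a cuspidal Saito--Kurokawa representation \cite{PS} can have the same finite part and contribute to the same degree of cohomology. No Hecke operator separates them.

In this paper $G$ is one of the following groups, over an arbitrary number field $F$.
\begin{itemize}
\item[(U)] The unitary group of a hermitian space over a division algebra $D$ with an involution of the second kind, where $D$ is split at the archimedean places of its center.
\item[(Sp)] The symplectic group $Sp_{2N}$.
\item[(O)] The group $SO(W)$ or $GSpin(W)$, for any non-degenerate quadratic space $W$ of odd dimension.
\end{itemize}
The condition on $D$ is automatic if $D$ has odd index or totally imaginary center. Our main result answers the question for these groups in every weight, cf.\ Thm.\ \ref{thm:main}.

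\begin{thm}
Let $\Pi$ be a cuspidal automorphic representation of $G(\A)$, cohomological with respect to $E_\mu$, and let $\sigma\in\Aut(\C)$. Then there is a cuspidal automorphic representation $\Xi$ of $G(\A)$, cohomological with respect to ${}^\sigma\!E_\mu$, with $\Xi_f\cong{}^\sigma\Pi_f$.
\end{thm}

For the first two families we obtain the multiplicities as well, cf.\ Thm.\ \ref{thm:main} and Cor.\ \ref{cor:hecke}.

\begin{thm}
In cases {\rm(U)} and {\rm(Sp)} there is, for each $q$ and $\sigma$, an isomorphism of $G(\A_f)$-modules
$${}^\sigma\!H^q_{cusp}(G,E_\mu)\cong H^q_{cusp}(G,{}^\sigma\!E_\mu).$$
In particular, the characteristic polynomial of a $\Q$-valued Hecke operator on the cuspidal cohomology of given degree and level has coefficients in the rationality field of $E_\mu$.
\end{thm}

The proof has three steps. First, in Thm.\ \ref{thm:rational}, we show that $\sigma$ acts on the $(\fg,K)$-cohomology of the whole discrete spectrum, compatibly with characteristic classes and with constant terms in the discrete spectrum of maximal Levi subgroups. Rational structures on the cohomology of the discrete spectrum come from weighted cohomology, see \cite{GHM,Nair,CKT}. To control the constant terms we need a finer truncation, defined by Hecke eigenvalues.

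Secondly, in Prop.\ \ref{prop:local}, we identify the constant term on the cohomology of a Vogan--Zuckerman module with a restriction map between compact symmetric spaces. In the lowest degree this is close to the non-vanishing theorem of Rohlfs--Speh \cite{RS}.

Thirdly, we extract from these data a numerical invariant which is positive on cuspidal representations and zero on residual ones. In case (O) it exists because $1+z^{2m+1}$ has a factor of degree $m$ with positive coefficients.

We do not settle the question for all reductive groups. Even orthogonal, quaternionic and exceptional groups are not covered, see Rem.\ \ref{rem:limits}. Nor do we claim that cuspidal cohomology is a rational \emph{subspace} of Betti cohomology.

\section{The groups and their Levi subgroups}

\subsection{Parabolic subgroups}
In case (U) let $F'$ be the center of $D$. In the other cases put $D=F'=F$. Let $\ell$ be the Witt index. The standard parabolic $F$-subgroups $Q=M_QN_Q$ correspond to the subsets $I(Q)\subseteq\{1,\dots,\ell\}$, with $I(G)=\emptyset$. The subgroup $P_k$ with $I(P_k)=\{k\}$ has Levi factor $GL_k(D)\times G_k$, where $G_k$ is of the same type as $G$.

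\subsection{Cohomology}\label{sect:coh}
Let $A_G$ be the diagonally embedded central subgroup $\R_+$ of $G_\infty$ if $G=GSpin(W)$, and the trivial group otherwise. Let $K$ be a maximal compact subgroup of $G_\infty^\circ$. Put $X=G_\infty/KA_G$, and let $\fg=\fk\oplus\fp$ be the complexified Lie algebra of $G_\infty/A_G$, with Cartan involution $\theta$.

Let $E_\mu$ be an irreducible algebraic representation of $({\rm Res}_{F/\Q}G)(\C)$. The twists ${}^\sigma\!E_\mu$ and ${}^\sigma\Pi_f$ are defined by extension of scalars along $\sigma$, as in \cite[\S7.1]{GR} and \cite[\S2]{GaR}. There is a $\sigma$-linear $G(F)$-isomorphism $E_\mu\to{}^\sigma\!E_\mu$. We abbreviate
$$H^*(Y)=H^*(\fg,K;Y\otimes E_\mu),$$
also when $Y$ is a complex of modules.

Automorphic forms are taken to transform under $A_G$ by the inverse of the character of $A_G$ on $E_\mu$. Whenever we speak of unitarity or of exponents, we first twist by the positive character of $G(\A)$ which makes this action trivial. The twist is the same for $E_\mu$ and ${}^\sigma\!E_\mu$.

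We fix an open compact subgroup $K_f\subset G(\A_f)$, as small as we please, and all forms are $K_f$-invariant. Accordingly, $G(\A_f)$-equivariance refers to the Hecke algebra of level $K_f$.

\subsection{Segments}\label{sect:segments}
For a cuspidal representation $\rho$ of $GL_r(\A_{F'})$ put $\deg\rho=r$, and let $\ex(\rho)$ be the real number for which $\rho|\cdot|^{-\ex(\rho)}$ is unitary. By \cite{MW1} and \cite[\S18]{BR}, the Jacquet--Langlands correspondence identifies the discrete series automorphic representations $\delta$ of the groups $GL_k(D)$ with the \emph{segments}
$$[\delta]=\{\rho,\rho|\cdot|,\dots,\rho|\cdot|^{a-1}\}$$
whose length $a$ is divisible by a certain integer $d(\rho)$. The representation $\delta$ is cuspidal if and only if $a=d(\rho)$. In general its cuspidal support is obtained by cutting the segment into pieces of that length. We let $\ex(\delta)$ be the mean of the exponents in $[\delta]$.

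Put $\rho^*=(\rho^c)^\vee\otimes\omega$. Here $c$ generates ${\rm Gal}(F'/F)$, and $\omega$ is trivial unless $G=GSpin(W)$, in which case it is the central character of the forms under consideration. We call $\rho$ \emph{self-dual} if $\rho^*\cong\rho|\cdot|^{-2\ex(\rho)}$. This property is stable under real twists.

\section{Automorphic forms and their constant terms}

\subsection{Franke's filtration}
Let $\cA_Q$ be the space of automorphic forms on $M_Q(F)N_Q(\A)\backslash G(\A)$ with the generalized infinitesimal character of $E_\mu^\vee$. Let $\cA_{dis}\subseteq\cA_G$ be the subspace of square-integrable forms.

An \emph{exponent} of a form is the real part of a normalized cuspidal exponent. It is a vector $\chi\in\R^\ell$. Put $S_k(\chi)=\chi_1+\dots+\chi_k$ and $\chi_{\ell+1}=0$. By \cite[I.4.11]{MW2}, a form in $\cA_G$ is square-integrable if and only if, for every $Q$, its exponents along $Q$ satisfy $S_k(\chi)<0$ for all $k\in I(Q)$.

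Write $\lambda\leq\lambda'$ if $S_k(\lambda)\leq S_k(\lambda')$ for all $k$, and call $\sum_kS_k(\lambda)$ the height of $\lambda$. Say that $\lambda$ is $Q$-dominant if $\lambda_k\geq\lambda_{k+1}$ for $k\notin I(Q)$. Let $\chi_Q$ be the least $Q$-dominant vector obtained from $\chi$ by adding non-negative multiples of the simple roots of $M_Q$. Then
\begin{equation}\label{eq:retract}
S_k(\chi_Q)=S_k(\chi)\ \ \text{for }k\in I(Q),\qquad \chi_{Q'}\leq\chi_Q\ \ \text{for }Q'\subseteq Q.
\end{equation}
Define $Q_\lambda\subseteq Q$ by $I(Q_\lambda)=I(Q)\cup\{k:\lambda_k\neq\lambda_{k+1}\}$. If $Q_\lambda=Q$, let $\cT_Q(\lambda)$ be the space of forms in $\cA_Q$ all of whose exponents satisfy $\chi_Q=\lambda$.

We filter $\cA_Q$ by the largest height of $\chi_Q$, as $\chi$ runs through the exponents of a form. This filtration is finite. We use Franke's theorem in the following form, see \cite[Thm.\ 14 and its proof]{Fra} and the exposition \cite{Wal}.

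\begin{thm}[Franke]\label{thm:franke}
\begin{enumerate}
\item The graded piece of $\cA_Q$ of height $t$ is isomorphic to $\bigoplus_\lambda\cT_{Q_\lambda}(\lambda)$, where $\lambda$ runs through the $Q$-dominant vectors of height $t$. The $\lambda$-component of this isomorphism is the part of the constant term along $Q_\lambda$ with central exponent $\lambda$.
\item The space $\cT_Q(\lambda)$ is spanned by the derivatives of the Eisenstein series on $M_Q$ attached to discrete series representations of Levi subgroups, at points of real part $\lambda$.
\end{enumerate}
\end{thm}

In particular $\cT_G(0)=\cA_{dis}\oplus\cA_{cont}$, where $\cA_{cont}$ comes from the proper Levi subgroups. The constant term map
\begin{equation}\label{eq:split}
\cA_{cont}\longrightarrow\bigoplus_k\cT_{P_k}(0)
\end{equation}
has an equivariant left inverse. Indeed, start with a derivative of a unitary Eisenstein series attached to $M_R$, take the discrete part of exponent $0$ of its constant term along $R$, and form the Eisenstein series again. By the functional equations this multiplies the original form by a non-zero constant depending only on $R$.

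\subsection{The cuspidal supports of square-integrable forms}
The spaces $\cA_Q$ decompose according to cuspidal supports $\fc=(\tau_1,\dots,\tau_j;\pi_0)$, taken up to association in $G$, compatibly with constant terms \cite{FS,MW2}. The \emph{members} of $\fc$ are the elements of the segments $[\tau_i]$ and their images under $*$, counted with multiplicity.

At each embedding of $F'$, view the infinitesimal character of $E_\mu^\vee$ in the standard representation of the dual group. For our groups its entries are distinct and congruent modulo $\Z$. Hence
\begin{equation}\label{eq:regular}
\text{the infinitesimal characters of two members of $\fc$ have no common entry.}
\end{equation}

We call $\fc$ \emph{self-dual} if all its members are. Their exponents then lie in $\frac12\Z$, and
\begin{equation}\label{eq:sign}
\text{a segment contained in $\textstyle\bigcup_i[\tau_i]$ has only positive or only negative exponents.}
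\end{equation}
Otherwise the segment contains some $\rho\cong\rho^*$ of exponent $0$, or a pair $\rho,\rho^*$ of exponents $\pm\frac12$. In both cases $\rho$ is a member twice, against \eqref{eq:regular}.

The next lemma is in accordance with M\oe glin's description of the residual spectrum \cite{Moe}. We give a direct proof.

\begin{lem}\label{lem:selfdual}
The cuspidal support of an irreducible $\Pi\subseteq\cA_{dis}$ is self-dual.
\end{lem}
\begin{proof}
We use induction on $\ell$, and may assume that $\Pi$ is not cuspidal. Let $\varpi_k$ be the unit vector in the direction $(1,\dots,1,0,\dots,0)$, with $k$ ones. Let $-a<0$ be the largest of the numbers $\<\chi,\varpi_k\>$, where $\chi$ is an exponent of $\Pi$ along some $Q$ and $k\in I(Q)$. Fix $k$ for which it is attained.

The part of the constant term along $P_k$ with central exponent $-a\varpi_k$ is square-integrable modulo the center. Indeed, its exponents along $Q$ satisfy
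$$\<\chi+a\varpi_k,\varpi_{k'}\>\leq-a+a\<\varpi_k,\varpi_{k'}\><0\qquad(k'\in I(Q),\ k'\neq k).$$
So $\Pi$ has the cuspidal support of some $\delta\otimes\Pi'$, with $\delta$ and $\Pi'$ discrete, $\ex(\delta)<0$ and $\Pi'$ unitary. The support of $\Pi'$ is self-dual by induction.

Since $\Pi$ and $\Pi'$ are unitary, the eigenvalues of their Satake parameters in the standard representation are stable under $\alpha\mapsto\bar\alpha^{-1}$. By Jacquet--Shalika \cite{JS}, the multiset $[\delta]\cup[\delta]^*$ is therefore stable under $\rho\mapsto\rho|\cdot|^{-2\ex(\rho)}$. Let $\rho$ be the lowest element of $[\delta]$, of exponent $-x$. All exponents in $[\delta]$ are less than $x$. So $\rho|\cdot|^{2x}$ is the element of $[\delta]^*$ of exponent $x$, which is $\rho^*$.
\end{proof}

\subsection{Truncated complexes}\label{sect:trunc}
Passing from normalized to unnormalized induction from $P_k$, and undoing the twist of Section \ref{sect:coh}, multiplies a representation of $GL_k(D)$ by a character $|\cdot|^{\kappa_k}$. A \emph{label} of size $k$ is a multiset $\xi$ of cuspidal representations of general linear groups over $F'$, of total degree $k\cdot{\rm ind}(D)$, whose isobaric sum becomes regular algebraic after twisting by $|\cdot|^{\kappa_k}$.

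If $k\in I(Q)$, a cuspidal support for $M_Q$ determines a label of size $k$, namely the union of the segments which lie in $GL_k(D)$. For a chain of labels $\xi_1\subsetneq\dots\subsetneq\xi_j$, let $Q$ be the parabolic subgroup for which $I(Q)$ is the set of their sizes. Let $\cA(\xi_1,\dots,\xi_j)$ be the direct summand of $\cA_Q$ with these labels.

For a set $\fB$ of labels, the alternating sums of the constant term maps define a complex
$$\cA^\bullet(\fB):\qquad\cA_G\longrightarrow\bigoplus_{\xi\in\fB}\cA(\xi)\longrightarrow\bigoplus_{\xi_1\subsetneq\xi_2\text{ in }\fB}\cA(\xi_1,\xi_2)\longrightarrow\cdots$$
We shall use three sets $\fB^>\subseteq\fB^\geq\subseteq\fB^\sharp$. The first two are defined by $\sum_{\rho\in\xi}\deg(\rho)\ex(\rho)>0$ and $\geq0$, respectively. The third consists of the labels which contain \emph{some} $\rho$ with $\ex(\rho)\geq0$. There are projections $\cA^\bullet(\fB^\sharp)\to\cA^\bullet(\fB^\geq)\to\cA^\bullet(\fB^>)$.

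\begin{prop}\label{prop:trunc}
\begin{enumerate}
\item The inclusion $\cT_G(0)\to\cA^\bullet(\fB^>)$ is a quasi-isomorphism.
\item If $\fc$ is self-dual, then $\cA^\bullet(\fB^\sharp)_\fc$ is a resolution of $\cA_{dis,\fc}$.
\item The image of $H^*(\cA^\bullet(\fB^\sharp))$ in $H^*(\cA^\bullet(\fB^>))$ is the summand $H^*(\cA_{dis})$.
\end{enumerate}
\end{prop}
\begin{proof}
By \eqref{eq:retract} the differentials respect the filtrations. On the graded piece of height $t$ they preserve the index $\lambda$ of Thm.\ \ref{thm:franke}: if $\chi_Q$ has height at most $t$ and $\chi_{Q'}$ has height $t$, then $\chi_Q=\chi_{Q'}$. So the graded complex is a direct sum over $\lambda$.

The terms of the $\lambda$-summand are indexed by sets $I=I(Q)$ which contain every $k$ with $\lambda_k<\lambda_{k+1}$. Adding to $I$ an index $k$ with $\lambda_k>\lambda_{k+1}$ does not change $Q_\lambda$, and the corresponding component of the differential is the identity up to sign. Hence the $\lambda$-summand is acyclic as soon as there is such a $k$ at which all its labels belong to $\fB$.

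Let $\fB$ be $\fB^>$ or $\fB^\geq$, and let $\lambda\neq0$. The condition at $k$ is $S_k(\lambda)>0$, respectively $S_k(\lambda)\geq0$. If the $\lambda$-summand is non-zero, then no $k$ has both $S_k(\lambda)<0$ and $\lambda_k<\lambda_{k+1}$. Since
$$\sum_kS_k(\lambda)(\lambda_k-\lambda_{k+1})=\sum_k\lambda_k^2>0,$$
some $k$ has $S_k(\lambda)>0$ and $\lambda_k>\lambda_{k+1}$. So only $\lambda=0$ contributes. This proves (1). It also shows that the subcomplex $\bigoplus_Q\cT_Q(0)$ of $\cA^\bullet(\fB^\geq)$ is quasi-isomorphic to the whole.

Now let $\fc$ be self-dual and $\fB=\fB^\sharp$. By Thm.\ \ref{thm:franke} (2), the support of $\cT_{Q_\lambda}(\lambda)_\fc$ in a general linear factor of $M_{Q_\lambda}$ is a union of segments whose mean is the value of $\lambda$ on that factor. By \eqref{eq:sign} this value is non-zero, and all exponents in the factor have its sign. So the condition at $k$ is that $\lambda_i>0$ for some $i\leq k$.

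If $\lambda$ has a positive coordinate, take for $k$ the last one. Then $\lambda_k>\lambda_{k+1}$, and the summand is acyclic. If $\lambda\neq0$ has none, the index of its last non-zero coordinate must belong to $I$ but violates the condition, and the summand is zero. For $\lambda=0$ there remains $\cT_G(0)_\fc=\cA_{dis,\fc}$ in degree $0$. Since the kernel of the first differential consists of square-integrable forms, (2) follows.

By (2) and Lem.\ \ref{lem:selfdual}, the image in (3) contains $H^*(\cA_{dis})$. The map factors through $H^*(\cA^\bullet(\fB^\geq))$, so its image lies in the kernel of $H^*(\cT_G(0))\to\bigoplus_kH^*(\cT_{P_k}(0))$. This kernel is $H^*(\cA_{dis})$, because \eqref{eq:split} has a left inverse.
\end{proof}

\begin{defn}
A cuspidal representation $\tau$ of $GL_k(D)$, $1\leq k\leq\ell$, is \emph{negative} if $[\tau]$ is a label and all its exponents are negative.
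\end{defn}

For such $\tau$ let $c_\tau:\cA_G\to\cA([\tau])$ be the constant term. By Section \ref{sect:segments},
$$\cA([\tau])=\Ind_{P_k}^G\big(\tau\otimes\C[\log|\det|]\otimes\cA_{G_k}\big),$$
where the forms on $G_k$ have the infinitesimal character determined by $\mu$ and $\tau$. Let $\cA_{dis,\tau}$ be the subspace defined by the square-integrable forms on $G_k$.

\begin{cor}\label{cor:detect}
We have $c_\tau(\cA_{dis})\subseteq\cA_{dis,\tau}$. A form in $\cA_{dis}$ is cuspidal if and only if it is killed by $c_\tau$ for all negative $\tau$.
\end{cor}
\begin{proof}
By Lem.\ \ref{lem:selfdual} and Prop.\ \ref{prop:trunc} (2), all general linear components of a cuspidal constant term of a form in $\cA_{dis}$ are negative. The first assertion follows from the criterion of square-integrability. For the second, take for $\tau$ the first component of a non-zero cuspidal constant term.
\end{proof}

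\section{Rational structures}

\subsection{The action on labels}
If $\rho|\cdot|^\kappa$ is regular algebraic for some $\kappa\in\R$, put ${}^\sigma\!\rho={}^\sigma(\rho|\cdot|^\kappa)|\cdot|^{-\kappa}$. This is cuspidal by \cite[Thm.\ 3.13]{Clo}. It has the same exponent as $\rho$, since $\sigma$ preserves the weight of an algebraic Hecke character. So $\sigma$ acts on labels, and it preserves inclusions and the three sets $\fB^>$, $\fB^\geq$, $\fB^\sharp$.

Let $\mathbb T_k$ be the $\Q$-valued spherical Hecke algebra of $GL_k(D)$ outside a large finite set of places. A label $\xi$ of size $k$, twisted by $|\cdot|^{\kappa_k}$, defines a character of $\mathbb T_k$, which determines $\xi$ by \cite{JS}. The composite of this character with $\sigma$ is the character of ${}^\sigma\xi$, cf.\ \cite[\S3]{Clo}.

Finally, $\sigma$ permutes the negative representations. Indeed, a real twist of a negative $\tau$ is cohomological by \cite{SR}. By \cite[Prop.\ 7.21]{GR}, the segment ${}^\sigma[\tau]$ therefore belongs to a discrete series representation, so $d({}^\sigma\!\rho)$ divides $d(\rho)$ for $\rho\in[\tau]$. The same argument for $\sigma^{-1}$, applied to a subsegment of length $d({}^\sigma\!\rho)$, gives equality. We write $[{}^\sigma\tau]={}^\sigma[\tau]$.

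\subsection{The truncated complexes in Betti cohomology}
The ring $H^*(BK,\Q)$ acts on $(\fg,K)$-cohomology through its Chern--Weil forms on $X$. For a negative $\tau$ of size $k$ and a set $\fB$ of labels for $G_k$, put
$$\cA^\bullet_\tau(\fB)=\Ind_{P_k}^G\big(\tau\otimes\C[\log|\det|]\otimes\cA^\bullet_{G_k}(\fB)\big).$$
This is the sum of the $\cA(\xi_1,\dots,\xi_j)$ with $\xi_1=[\tau]$ and $\xi_i\setminus[\tau]\in\fB$ for $i>1$.

No label in $\fB^\sharp$ is contained in $[\tau]$. So there is an exact sequence
\begin{equation}\label{eq:conn}
0\to\cA^\bullet_\tau(\fB^\sharp)[-1]\to\cA^\bullet(\fB^\sharp\cup\{[\tau]\})\to\cA^\bullet(\fB^\sharp)\to0 .
\end{equation}
On the classes coming from $\cA_{dis}$ its connecting map is induced by $c_\tau$.

\begin{prop}\label{prop:betti}
There are $\sigma$-linear isomorphisms from $H^*(\cA^\bullet(\fB))$ and $H^*(\cA^\bullet_\tau(\fB))$ to the corresponding spaces for ${}^\sigma\!E_\mu$, ${}^\sigma\fB$ and ${}^\sigma\tau$. They commute with $G(\A_f)$, with $H^*(BK,\Q)$, with the projections attached to inclusions of sets of labels, and with the connecting map of \eqref{eq:conn}.
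\end{prop}
\begin{proof}
For each $Q$ consider the smooth vectors in the following complexes of $Q(\A_f)$-modules, where $C^*$ denotes group cochains:
\begin{align*}
B^1_Q&=C^*\big(Q(F),\,C^\infty(\pi_0(X)\times Q(\A_f))\otimes E_\mu\big),\\
B^2_Q&=C^*\big(Q(F),\,\Omega^*(X\times Q(\A_f))\otimes E_\mu\big),\\
B^3_Q&=\big(\Omega^*(X\times Q(\A_f))\otimes E_\mu\big)^{Q(F)}.
\end{align*}
The complex $B^3_Q$ is the $(\fg,K)$-complex of a space of functions on $Q(F)\backslash(G_\infty\times Q(\A_f))$. Let $B^4_Q$ be the complex defined by the left $N_Q(\A)$-invariant functions. We have quasi-isomorphisms
$$B^1_Q\longrightarrow B^2_Q\longleftarrow B^3_Q\longrightarrow B^4_Q .$$
For the first two this holds because the components of $X$ are contractible and $Q(F)$ acts properly at each finite level. The third is the constant term, and the assertion is the theorem of van Est--Nomizu.

The group $N_Q(\A_f)$ acts trivially on $B^4_Q$, and taking its coinvariants is exact. So, with unnormalized induction, the four complexes
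$$C^i_Q=\big(\Ind_{Q(\A_f)}^{G(\A_f)}(B^i_Q)_{N_Q(\A_f)}\big)^{K_f}$$
are still quasi-isomorphic. The $(\fg,K)$-complex of $\cA_Q\otimes E_\mu$ embeds in $C^4_Q$. This is a quasi-isomorphism by Kostant's theorem and \cite[Thm.\ 18]{Fra}, applied to $M_Q$.

For $Q'\subseteq Q$, restriction (for $i=4$, the constant term) gives maps $C^i_Q\to C^i_{Q'}$. The algebras $\mathbb T_k$, $k\in I(Q)$, act on $C^i_Q$ through the Levi quotient. They commute with each other, with the Hecke algebra of $G$ and with all the maps above, already on cochains.

Only finitely many labels occur at level $K_f$, for $E_\mu$ or for ${}^\sigma\!E_\mu$, so we may replace $\fB$ by a large finite subset. For each chain of labels, localize $C^i_Q$ at the corresponding maximal ideals of the algebras $\mathbb T_k\otimes\C$, and form the total complex over all chains. On $\cA_Q$ this localization gives $\cA(\xi_1,\dots,\xi_j)$. Since localization is exact, the total complex for $i=1$ computes $H^*(\cA^\bullet(\fB))$. The same holds for $\cA^\bullet_\tau(\fB)$ and for the sequence \eqref{eq:conn}. On these complexes the map $E_\mu\to{}^\sigma\!E_\mu$ induces the desired isomorphisms.

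It remains to consider a class in $H^*(BK,\Q)$. Evaluated on the $G(F)$-equivariant $K$-bundle $G_\infty/A_G\to X$, it is represented by a cocycle in $C^*(G(F),\Q^{\pi_0(X)})$. This cocycle is cohomologous to the Chern--Weil form in $C^*(G(F),\Omega^*(X))$. Cup product with a cochain of the latter complex commutes with $Q(\A_f)$ and with restriction. So the two representatives act in the same way on the cohomology of the total complexes, and the action of the rational one commutes with $\sigma$.
\end{proof}

\subsection{}
For an irreducible admissible representation $\Pi_f$ of $G(\A_f)$ put
$$V=V(\Pi_f,\mu)=\Hom_{G(\A_f)}(\Pi_f,H^*(\cA_{dis})).$$
This space is finite-dimensional. For negative $\tau$ let $U_\tau\subseteq V$ be the kernel of the map induced by $c_\tau:H^*(\cA_{dis})\to H^*(\cA_{dis,\tau})$.

\begin{thm}\label{thm:rational}
There is a $\sigma$-linear graded isomorphism $V(\Pi_f,\mu)\to V({}^\sigma\Pi_f,{}^\sigma\!\mu)$ which commutes with $H^*(BK,\Q)$ and maps $U_\tau$ onto $U_{{}^\sigma\tau}$ for every negative $\tau$.
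\end{thm}
\begin{proof}
The isomorphism is given by Prop.\ \ref{prop:trunc} (3) and Prop.\ \ref{prop:betti}.

The quasi-isomorphisms and the left inverse used in the proof of Prop.\ \ref{prop:trunc} (3) are maps of modules, so we may apply them to $G_k$ and induce. This identifies $H^*(\cA_{dis,\tau})$ with the image of $H^*(\cA^\bullet_\tau(\fB^\sharp))$ in $H^*(\cA^\bullet_\tau(\fB^>))$. Together with the connecting map of \eqref{eq:conn} we get a map
$$H^*(\cA^\bullet(\fB^\sharp))\longrightarrow H^*(\cA_{dis})\oplus H^*(\cA_{dis,\tau})$$
which commutes with $\sigma$.

Restrict to the central character of $\Pi_f$, and suppose that the elements of $[\tau]$ are self-dual. By Lem.\ \ref{lem:selfdual}, for $G$ and for $G_k$, only self-dual supports occur on the right. By Prop.\ \ref{prop:trunc} (2), the image of our map is therefore the graph of $c_\tau$. The corresponding image for ${}^\sigma\tau$ is then also the graph of a map. It contains the graph of $c_{{}^\sigma\tau}$, so it equals it. Thus $U_\tau$ is mapped onto $U_{{}^\sigma\tau}$.

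If the elements of $[{}^\sigma\tau]$ are self-dual, we argue with $\sigma^{-1}$. If neither segment is self-dual, both constant terms vanish by Lem.\ \ref{lem:selfdual}.
\end{proof}

\section{Constant terms of cohomological representations}

\subsection{Vogan--Zuckerman modules}\label{sect:vz}
We recall some results of \cite{VZ}. An irreducible unitary $(\fg,K)$-module $\pi$ with $H^*(\pi)\neq0$ is attached to a $\theta$-stable parabolic subalgebra $\fq=\fl\oplus\fu$. We take $\fl$ without compact simple factors. Here $\fl$ and $\fu$ are the zero eigenspace and the sum of the positive eigenspaces of an element $x\in\fk$.

The lowest $K$-type $\pi_{min}$ has a one-dimensional highest $x$-eigenspace $\C v$. Its eigenvalue is
\begin{equation}\label{eq:ktype}
\big(\Lambda+\rho(\fu\cap\fp)-\rho(\fu\cap\fk)\big)(x),
\end{equation}
where $\Lambda$ is the infinitesimal character, chosen positive on $\fu$. The highest weights of the other $K$-types are obtained from that of $\pi_{min}$ by adding weights of $\fu\cap\fp$.

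Let $v^*\in\pi_{min}^\vee$ be the $x$-eigenvector dual to $v$. Every cochain of $\pi\otimes E_\mu$ is closed and takes values in $\pi_{min}\otimes E_\mu$. Its contraction with $v^*$ has the form $e_0\otimes\omega_\fu\wedge\eta$, where $e_0$ spans the lowest $x$-eigenspace of $E_\mu$ and $\omega_\fu$ is a form of top degree on $\fu\cap\fp$. The form $\eta$ runs through
$$H(\fl):=\big(\textstyle\bigwedge(\fl\cap\fp)^\vee\big)^{\fl\cap\fk},$$
the cohomology of the compact dual of the symmetric space of $\fl$. Thus $H^*(\pi)\cong H(\fl)$ up to a shift of degrees, and characteristic forms act through their restrictions to $\fl\cap\fp$.

\subsection{Embeddings into induced representations}
In this subsection $P=MN$ is a parabolic subgroup of $G_\infty^\circ/A_G$ with $\theta$-stable Levi factor, and $K_M=K\cap M$. Let $\lambda:M\to\R$ be a character with $\<\lambda,\alpha\>>0$ for all roots $\alpha$ of $\fn$. For an irreducible unitary $(\fm,K_M)$-module $\pi'$ put
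$$J=\Ind_P(\pi'\otimes e^{-\lambda})\ \subset\ \tilde J=\Ind_P(\pi'\otimes e^{-\lambda}\otimes\C[\lambda]).$$

\begin{prop}\label{prop:local}
Let $\pi$ be as in Section \ref{sect:vz} and let $\psi:\pi\to J$ be a non-zero homomorphism. Then $\psi$ is unique up to a scalar. After conjugating $\fq$ by $K$, the following holds.
\begin{enumerate}
\item The algebra $\fl$ contains the center of $\fm$, and $\rho(\fn\cap\fl)=\lambda$. The restriction of $\pi'$ to $M^\circ$ contains a Vogan--Zuckerman module whose Levi subalgebra $\fl_M$ satisfies $\fl_M\cap\fp=\fl\cap\fm\cap\fp$.
\item The kernel of $H(\fl)\cong H^*(\pi)\to H^*(\tilde J)$ is the kernel of the restriction map $H(\fl)\to H(\fl\cap\fm)$.
\end{enumerate}
\end{prop}
\begin{proof}
(1): The infinitesimal character of $\pi'$ is real, regular and integral. By Salamanca-Riba \cite{SR}, the restriction of $\pi'$ to $M^\circ$ contains a Vogan--Zuckerman module, attached to some $\fl_M\oplus\fu_M$, where $\fl_M$ has no compact simple factors.

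Let $\fh$ be a maximally split $\theta$-stable Cartan subalgebra of $\fl_M$. Let $\rho_M$ be the half-sum of a positive system of $\fl_M$ which is compatible with the split part of $\fh$. By \cite[Thm.\ 6.16]{VZ}, the Langlands parameter of $\pi'$ has differential $\Lambda_c+\rho_M$, where $\Lambda_c$ is $\theta$-fixed and orthogonal to the roots of $\fl_M$. Put $\Lambda=\Lambda_c+\rho_M+\lambda$ and $\nu=\frac12(\Lambda-\theta\Lambda)$. Induction in stages embeds $J$ in a representation
$$Y=\Ind_{P'}(\delta\otimes e^{-\nu}),$$
where $\delta$ is in the discrete series, $P'\subseteq P$, and $\nu$ is dominant for $P'\cap M$. The weight $\Lambda$ is regular and integral, and we order the roots by it. We claim that
\begin{equation}\label{eq:noflip}
\text{no root $\alpha$ of $\fn$ satisfies $\alpha<0<\theta\alpha$.}
\end{equation}
Write $\theta\rho_M=w\rho_M$, with $w$ in the Weyl group of $\fl_M$. Then $\theta\Lambda=w(\Lambda-2\lambda)$, so $\<\Lambda,\theta\alpha\><\<\Lambda,w^{-1}\alpha\>$. The simple coroots of $\fl_M$ take the value $1$ on $\Lambda$, so they are simple for $\fg$. Hence $w^{-1}\alpha$ has the sign of $\alpha$, which proves the claim.

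We now pass from $P'$ to a parabolic subgroup for which $\nu$ is dominant, crossing only walls of restricted roots $\beta$ of $P'$ with $\<\nu,\beta\><0$. These occur in $\fn$. By \eqref{eq:noflip}, every root $\alpha$ of the Levi subgroup attached to such a wall has the same sign as $\theta\alpha$. By Speh--Vogan \cite[Thm.\ 6.19]{SV}, a generalized principal series with regular infinitesimal character and with this property is irreducible. The two inductions to that Levi subgroup have the same character, so they are isomorphic.

Thus $Y$ is isomorphic to a standard representation in the order in which the Langlands constituent is the unique irreducible submodule. This submodule is $\pi$. Hence $\psi$ is unique up to a scalar, and $\pi_{min}$ has multiplicity one in $Y$, cf.\ \cite[Ch.\ 6]{Vog}.

Next we apply \cite[Thm.\ 6.16]{VZ} to $\pi$. By the uniqueness of Langlands parameters we may conjugate $\fq$ so that $\fh$ is maximally split in $\fl$, the roots of $\fu$ are positive, and $\nu$ is the split part of the half-sum of the positive roots of $\fl$. The roots with $\alpha$ and $\theta\alpha$ of opposite signs are then exactly the non-imaginary roots of $\fl$. Within $\fm$ they are also exactly the non-imaginary roots of $\fl_M$. So $\fl_M\subseteq\fl$ and $\fl_M\cap\fp=\fl\cap\fm\cap\fp$. By \eqref{eq:noflip} the roots of $\fn\cap\fl$ are positive. Comparing the two descriptions of $\nu$ gives $\rho(\fn\cap\fl)=\lambda$.

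(2): Let $\psi_0:\pi_{min}\to\pi'$ be $\psi$ followed by evaluation at the identity. By Frobenius reciprocity and multiplicity one, its image is an irreducible $K_M$-module. We first show that $\psi_0(v)\neq0$.

The number \eqref{eq:ktype} does not change if $\fu$ is replaced by $\fu_M$. Indeed, $x$ has the same eigenvalues on the compact and on the non-compact part of $\fu\cap(\fn+\theta\fn)$, and the roots of $\fu_M$ outside $\fu$ vanish on $x$. So every $K_M$-type of $\pi'$ has an $x$-eigenvalue at least as large as \eqref{eq:ktype}. Since $\psi_0$ commutes with $x$, it follows that $\psi_0(v)\neq0$. Consequently the image of the transpose of $\psi_0$ contains $v^*$, and is generated by $v^*$ under $K_M$.

By \cite[III.3.3]{BW}, the class of a cocycle of $J\otimes E_\mu$ is computed as follows. We evaluate at the identity, identify $\fp$ with $\fn\oplus(\fm\cap\fp)$, and project $\bigwedge\fn^\vee\otimes E_\mu$ onto the Kostant constituent $E'$ which matches the infinitesimal character of $\pi'\otimes e^{-\lambda}$. The resulting $(\fm,K_M)$-complex has zero differential. So the class attached to $\eta$ vanishes if and only if $e_0\otimes\omega_\fu\wedge\eta$ projects to zero.

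Write $\omega_\fu=\omega_{\fu\cap\fn}\wedge\omega_{\fu\cap\fm}$. The roots of $\fn$ which are positive on $\theta\Lambda$ are those of $\fu\cap\fn$. Hence $e_0\otimes\omega_{\fu\cap\fn}$ is Kostant's extremal vector in $E'$. The terms of $\eta$ which involve $(\fn\cap\fl)^\vee$ change the weight under the center of $M$, so they project to zero. The projection is therefore $e_0\otimes\omega_\fu\wedge\eta|_{\fl\cap\fm\cap\fp}$. This proves (2) with $J$ in place of $\tilde J$.

The map $H^*(J)\to H^*(\tilde J)$ is given by restricting forms on $\fm\cap\fp$ to the kernel of $\lambda$. So it suffices to show that $\eta|_{\fl\cap\fm\cap\fp}$ is killed by contraction with the vector dual to $\lambda$. Let $X_i$ be a real orthonormal basis of $\fn\cap\fl$, and put $k_i=X_i+\theta X_i$ and $p_i=X_i-\theta X_i$. By (1), the vector in question is proportional to $\sum_i[k_i,p_i]$. For $Z\in\fl\cap\fm\cap\fp$ we have $[k_i,Z]=\sum_ja_{ij}p_j$ with a symmetric matrix $(a_{ij})$. Since $\eta$ is alternating and invariant under the $k_i$, we get
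$$\sum_i\eta([k_i,p_i],Z_1,Z_2,\dots)=-\sum_{i,u}\eta(p_i,Z_1,\dots,[k_i,Z_u],\dots)=0.\qedhere$$
\end{proof}

\subsection{Marked blocks}\label{sect:marked}
Decompose $V$ according to the pairs $\iota=(\fc,\pi)$ of a cuspidal support and an irreducible $(\fg,K)$-module:
\begin{equation}\label{eq:V}
V=\bigoplus_\iota M_\iota\otimes H(\fl_\iota),\qquad M_\iota=\Hom(\pi\otimes\Pi_f,\cA_{dis,\fc}).
\end{equation}
Let $N_{\iota,\tau}\subseteq M_\iota$ be the subspace killed by $c_\tau$. By Cor.\ \ref{cor:detect}, the intersection $\bigcap_\tau N_{\iota,\tau}$ is the cuspidal part of $M_\iota$.

Suppose that $N_{\iota,\tau}\neq M_\iota$. The center of the enveloping algebra acts on $\cA_{dis}$ by a regular character, so the constant terms contain no logarithms. Thus $c_\tau$ maps $\pi$ to a direct sum of modules $J$ as in Prop.\ \ref{prop:local}, with $e^\lambda=|\det|^{-\ex(\tau)}$. For $\rho\in[\tau]$ put
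$$r=\deg\rho,\qquad d=d(\rho),\qquad n=d-2\ex(\tau).$$
These three numbers are the same for $\tau$ and ${}^\sigma\tau$.

Up to its center, $\fl$ is the Lie algebra of a product of classical groups acting on complementary subspaces of the standard representations. We call them \emph{blocks}. A block is \emph{marked by $\tau$} if it is not contained in $M$. Let $\Sigma$ be the set of real places of $F$, omitting in case (U) those which split in $F'$.

\begin{lem}\label{lem:marked}
At a place $v\in\Sigma$ the blocks marked by $\tau$ are the following.
\begin{itemize}
\item[(U)] There are $r$ blocks $U(a,n-a)$.
\item[(Sp)] There are $\lfloor r/2\rfloor$ blocks $U(a,n-a)$ and, if $r$ is odd, one block $Sp_{n-1}(\R)$.
\item[(O)] There are $\lfloor r/2\rfloor$ blocks $U(a,n-a)$ and, if $r$ is odd, one block $SO(2a,n+1-2a)$ with $a\geq1$. In the latter case $n$ is even.
\end{itemize}
The integer $a$ may vary from block to block. The intersections of these blocks with $M$ are, respectively,
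$$GL_d(\C)\times U(a-d,n-a-d),\quad GL_1(\R)\times Sp_{n-3}(\R),\quad GL_1(\R)\times SO(2a-1,n-2a).$$
At an archimedean place outside $\Sigma$, the marked blocks and their intersections with $M$ depend, up to isomorphism, only on $(r,d,n)$.

For given $\iota$, the set of marked blocks depends only on $\tau$, and different $\tau$ mark different blocks.
\end{lem}
\begin{proof}
By Clozel's purity lemma \cite[Lemme 4.9]{Clo}, $\rho_\infty$ is essentially tempered. So the Langlands exponents of $\tau_\infty$ form strings of length $d$. Hence the part of $\fl_M$ in the general linear factor of $M$ is a product of algebras $\mathfrak{gl}_d(\C)$, with at most one $\mathfrak{gl}_d(\R)$ for each real place of $F'$.

The cocharacter which defines $P$ has weights $0,\pm1$ on the standard representation, and its differential lies in $\fl$. So it cuts out in each block the stabilizer of a subspace or a flag whose outer steps have dimension $d$ or $0$. The equation $\rho(\fn\cap\fl)=\lambda$ shows that every block which meets the weight spaces $\pm1$ is marked, and it determines the size of the block. For example, the stabilizer of an isotropic $d$-space in $U(a,b)$ has $e^{\rho}=|\det|_\C^{(a+b-d)/2}$, so $a+b=n$. Counting dimensions gives the list.

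Outside $\Sigma$ the same equation shows that $\lambda$ vanishes on the center of each block. So the marked blocks are groups $GL_n(\C)$ or $GL_n(\R)$, with Levi subgroup $GL_d\times GL_{n-2d}\times GL_d$, and groups $Sp_{n-1}(\C)$ or $SO_{n+1}(\C)$, with the Levi subgroup attached to an isotropic line. At most one of them is different from $GL_n(\C)$, so their numbers are determined by $r$.

On a block, the entries of the infinitesimal character form strings of consecutive numbers. A block is marked if and only if these strings meet the entries of $\tau$. In that case the lowest entry of each string is an entry of $\tau$, because $\theta\Lambda$ is negative on $\fn\cap\fl$. Every $\tau$ with $N_{\iota,\tau}\neq M_\iota$ is a component of $\fc$. So the last assertion follows from \eqref{eq:regular}.
\end{proof}

Let ${\rm res}_\tau$ be the restriction map on $H(\fl_\iota)$ given by Prop.\ \ref{prop:local}. Put ${\rm res}_\tau=0$ if $N_{\iota,\tau}=M_\iota$. By Lem.\ \ref{lem:marked} its kernel is the same for all the modules $J$ which occur. The uniqueness in Prop.\ \ref{prop:local} therefore gives
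\begin{equation}\label{eq:kernel}
U_\tau=\bigoplus_\iota\big(N_{\iota,\tau}\otimes H(\fl_\iota)+M_\iota\otimes\ker{\rm res}_\tau\big).
\end{equation}

\section{The action of characteristic classes}

\subsection{The cohomology of a block}
For $v\in\Sigma$ we define classes $z_{v,j}\in H^*(BK,\Q)$. For $U(p,q)$, take the $j$-th power sum of the Chern roots of $U(p)$. For $Sp_{2N}(\R)$, take half the $j$-th power sum of the Chern roots of $U(N)$, with $j$ odd. For signature $(p,q)$ with $p$ even, take the $j$-th power sum of the Pontryagin roots of $SO(p)$. Each class acts on $H(\fl)$ as the sum of its actions on the blocks at $v$.

Let $\C^m$ have the basis $\epsilon_0,\dots,\epsilon_{m-1}$. Let $(e,h,f)$ be the $\mathfrak{sl}_2$-triple with $e\epsilon_i=\epsilon_{i+1}$ and $h\epsilon_i=(2i-m+1)\epsilon_i$. An \emph{elementary module} at $v$ is an exterior power $\bigwedge^a\C^m$, on which $z_{v,j}$ acts as the element $e^j$ of $\mathfrak{sl}_m$. It has the standard basis $\epsilon_I$, $|I|=a$. In case (Sp) we also admit the spin module of $\mathfrak{so}_{2m+1}$, which contains the odd powers of $e$. Its weight basis is indexed by the subsets of $\{1,\dots,m\}$.

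\begin{lem}\label{lem:blocks}
The cohomology of a block at $v\in\Sigma$ is a direct sum of tensor products of elementary modules. For a marked block, the restriction map kills some of the standard basis vectors. The others, which we call survivors, map to the standard basis of a module of the same kind. Explicitly:
\begin{enumerate}
\item In cases {\rm(U)} and {\rm(Sp)}, the block $U(a,n-a)$ gives $\bigwedge^a\C^n$. The vector $\epsilon_I$ survives if $I$ contains the first $d$ indices and none of the last $d$. The image is $\bigwedge^{a-d}\C^{n-2d}$.
\item The block $Sp_{2m}(\R)$ gives the spin module of $\mathfrak{so}_{2m+1}$. The subsets not containing $m$ survive. The image is the spin module of $\mathfrak{so}_{2m-1}$.
\item In case {\rm(O)}, the block $U(a,n-a)$ gives $\bigwedge^a(\C^{\lceil n/2\rceil}\oplus\C^{\lfloor n/2\rfloor})$, with basis $\epsilon_I\otimes\epsilon_{I'}$. For $n=2m+1$ the survivors are given by $0\in I$, $m\notin I$, and the image is $\bigwedge^{a-1}(\C^{m-1}\oplus\C^m)$. For $n=2m$ they are given by $0\in I$, $m-1\notin I'$, and the image is $\bigwedge^{a-1}(\C^{m-1}\oplus\C^{m-1})$.
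\item The block $SO(2a,2m+1-2a)$, $a\geq1$, gives two copies of $\bigwedge^a\C^m$. The survivors are the $\epsilon_I$ of the first copy with $0\in I$. The image is $\bigwedge^{a-1}\C^{m-1}$.
\end{enumerate}
\end{lem}
\begin{proof}
(1): Identify the Schur class $s_\nu$ of the Grassmannian with $\epsilon_{\nu_1+a-1}\wedge\dots\wedge\epsilon_{\nu_a}$. The $j$-th power sum then acts as $e^j$. Restriction sets $d$ Chern roots of each tautological bundle equal to zero. So it keeps exactly the partitions which fit into the smaller rectangle.

(2): The cohomology of the Lagrangian Grassmannian is the quotient of the ring of Schur $Q$-functions by the $Q_\nu$ with $\nu_1>m$, see \cite{Pra}. Here $z_{v,j}$ corresponds to the power sum $p_j$. One has $Q_\nu=\phi_{\nu_1}\phi_{\nu_2}\cdots1$, with operators $\phi_i$ which satisfy
$$\phi_i\phi_{i'}+\phi_{i'}\phi_i=2(-1)^i\delta_{i+i',0},\qquad[p_j,\phi_i]=\phi_{i+j},$$
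see \cite{Jing}. The $\phi_i$ with $|i|\leq m$ make the quotient an irreducible Clifford module, and those with $i>m$ act by zero. So $p_j$ differs from the spin action of $e^j$ by a scalar, which vanishes for reasons of degree. Restriction is the further quotient by the $Q_\nu$ with $\nu_1=m$.

(3): Now $z_{v,j}$ acts on $\bigwedge^a\C^n$ as $e^{2j}$. Separate the even from the odd indices, as in Littlewood's $2$-quotient of a partition, and use (1).

(4): The cohomology of the oriented Grassmannian is free over the subring generated by the Pontryagin classes, with basis $1$ and the Euler class. That subring is the cohomology of the Grassmannian of $a$-planes in $\C^m$, with Pontryagin roots in place of Chern roots. Restriction kills the Euler class and sets one Pontryagin root equal to zero.
\end{proof}

For the blocks outside $\Sigma$, and for the center of $\fl_\iota$, choose homogeneous bases of the cohomology. For a marked block, let the basis contain a basis of the kernel of restriction. This is possible because only one $\tau$ marks the block. Taking tensor products, we get a basis $B_\iota$ of $H(\fl_\iota)$ such that every $\ker{\rm res}_\tau$ is spanned by a subset of $B_\iota$.

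\subsection{A Lie algebra acting on $V$}
The following construction is in the spirit of Looijenga--Lunts \cite{LL}. For $v\in\Sigma$, let $\fs_v$ be the Lie subalgebra of $\prod_m\mathfrak{sl}_m(\Q)$ generated by $f$ and by the powers $e^j$ which correspond to the $z_{v,j}$. Here $m$ runs up to a bound depending only on $G$.

Under the principal $\mathfrak{sl}_2$, the algebra $\mathfrak{sl}_m$ is the sum of the irreducible modules with highest vectors $e,\dots,e^{m-1}$. So $\fs_v$ projects onto $\mathfrak{sl}_m$ in cases (U) and (O), and onto $\mathfrak{sp}_m$ or $\mathfrak{so}_m$ in case (Sp), according to the parity of $m$. Let $\fd_v$ be the centralizer of $h$ in $\fs_v$. It consists of tuples $H=(H_m)$ of diagonal matrices. Goursat's lemma gives the following.
\begin{itemize}
\item In cases (U) and (O), the $H_m$ are arbitrary diagonal matrices of trace zero.
\item In case (Sp), for any given $n$, the components $H_n$ and $H_{n-2}$ are arbitrary subject to $H_{m,i}=-H_{m,m-1-i}$.
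\end{itemize}

Put $\fs=\prod_v\fs_v$ and $\fd=\prod_v\fd_v$, and from now on let $(e,h,f)$ be the sum of the triples over $v\in\Sigma$. The algebra $\fs$ is generated by $f$ and the $z_{v,j}$, since $[[z_{v,1},f],f]$ is $-2$ times the $v$-component of $f$.

By Lem.\ \ref{lem:blocks} and \eqref{eq:V}, $\fs$ acts on $V$, and each $b\in B_\iota$ has a weight $\wt(b)\in\fd^\vee$. By Lem.\ \ref{lem:blocks} and \eqref{eq:kernel}, $V/U_\tau$ is again a sum of tensor products of elementary modules, so it carries its own action of $\fs$. The projection $V\to V/U_\tau$ commutes with the $z_{v,j}$, but not with $f$. If ${\rm res}_\tau(b)\neq0$, let $\wt_\tau(b)$ be the weight of the image of $b$ under this second action, and put
$$\gamma_\tau(b)=\wt(b)-\wt_\tau(b).$$
The unmarked blocks cancel in this difference. So $\gamma_\tau(b)$ is a sum of contributions from the blocks marked by $\tau$.

\subsection{Numerical invariants}
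Let $\tau$ run through a finite set of negative representations which contains all those with $c_\tau\neq0$ or $c_{{}^\sigma\tau}\neq0$. Let $\mathsf P_\iota$ be the polynomial in variables $u_\tau$, of degree at most one in each, whose value at the indicator function of any subset $T$ is
$$\mathsf P_\iota(1_T)=\dim\bigcap_{\tau\in T}N_{\iota,\tau}.$$
The empty intersection is $M_\iota$.

Let $g(b)$ be a complex-valued function of $\wt(b)$ and of the cohomological degree of $b$. For each $\tau$ let $t_\tau$ be a complex-valued function on $\fd^\vee$. Write $t_\tau(b)=t_\tau(\gamma_\tau(b))$ if ${\rm res}_\tau(b)\neq0$, and $t_\tau(b)=0$ otherwise.

\begin{prop}\label{prop:invariant}
The number
\begin{equation}\label{eq:invariant}
\sum_\iota\sum_{b\in B_\iota}g(b)\,\mathsf P_\iota\big((t_\tau(b))_\tau\big)
\end{equation}
is the same for $(\Pi_f,\mu)$ and $({}^\sigma\Pi_f,{}^\sigma\!\mu)$, provided that we take $t_{{}^\sigma\tau}=t_\tau$.
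\end{prop}
\begin{proof}
We use the following remark twice. On a finite-dimensional $\mathfrak{sl}_2$-module, the decreasing filtration by the eigenvalues of $h$ depends only on $e$, and $f$ is determined by $e$ and $h$. So a $\sigma$-linear isomorphism between two $\fs$-modules which commutes with the $z_{v,j}$ preserves this filtration. Its component of $h$-degree zero is then an isomorphism which commutes with $\fs$.

Apply this to the isomorphism of Thm.\ \ref{thm:rational}. By \eqref{eq:kernel} the $U_\tau$ are stable under $\fd$. So we obtain a $\sigma$-linear isomorphism $\Phi$ which preserves cohomological degrees, commutes with $\fs$, and maps $U_\tau$ onto $U_{{}^\sigma\tau}$.

Next apply the remark to the isomorphism induced by $\Phi$ on $V/U_\tau$, with the second action of $\fs$. This isomorphism commutes with the first action of $\fd$, and its component of degree zero commutes with both actions of $\fd$. Choose a total order on $\fd^\vee$, and order the pairs
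$$\Gamma_\tau(b)=\big(\wt_\tau(b)(h),\ \gamma_\tau(b)\big)$$
lexicographically. Put $\Gamma_\tau(b)=\infty$ if ${\rm res}_\tau(b)=0$. It follows that, for every $c$, the map $\Phi$ respects the subspaces
$$U_\tau^c=\bigoplus_{\Gamma_\tau(b)\geq c}M_\iota\otimes b\ \oplus\bigoplus_{\Gamma_\tau(b)<c}N_{\iota,\tau}\otimes b .$$

Choose one $c(\tau)$ for each $\tau$. The part of $\bigcap_\tau U_\tau^{c(\tau)}$ of a given weight and degree then has the same dimension on both sides. This proves the invariance of \eqref{eq:invariant} when each $t_\tau(b)$ is replaced by the indicator function of $\Gamma_\tau(b)<c(\tau)$.

Only finitely many values of $\Gamma_\tau$ occur. Any function of $\Gamma_\tau$ which vanishes at $\infty$ is a linear combination of these indicator functions. The zero function is among them, so we may take the coefficients to have sum one. Since $\mathsf P_\iota$ is affine in each variable, the proposition follows.
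\end{proof}

\section{Results on cuspidality}

\subsection{The choice of $g$}\label{sect:g}
In cases (U) and (Sp) fix a real number $T>0$ and put $g(b)=T^{\deg b}$.

In case (O), let $g_{m,0},\dots,g_{m,m-1}$ be the numbers
$$\exp\big(2\pi\sqrt{-1}\,j/(2m+1)\big),\qquad j\in\Z,\quad|j|\leq m/2,$$
in increasing order of $j$, omitting $j=0$ if $m$ is even. They have positive real part, and $g_{m,m-1-i}=g_{m,i}^{-1}$. Hence the polynomial
$$g_m(z)=\prod_i(1+g_{m,i}z)$$
is palindromic of degree $m$, has positive coefficients, and divides $1+z^{2m+1}$. Let $g(b)$ be the eigenvalue on $b$ of the element of $\prod_{v\in\Sigma}\prod_mSL_m(\C)$ with the diagonal entries $g_{m,i}$. This is a function of $\wt(b)$.

In all cases $g(b)$ is, up to a constant depending on $\pi$, a product over the tensor factors of $b$. Put
$$w(\pi)=\sum_{b\in B_\iota}g(b).$$
In cases (U) and (Sp) this is $\sum_q\dim H^q(\pi)\,T^q$. In case (O) it is a non-empty sum of products of coefficients of the $g_m$, so $w(\pi)>0$.

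\subsection{The choice of $t_\tau$}
We have no control over the signatures of the marked blocks, and they might change under $\sigma$. The point of the next lemma is that one function works for all of them.

\begin{lem}\label{lem:t}
There is a function $t$ on $\fd^\vee$, depending only on $g$ and $(r,d,n)$, such that
$$\sum_{b\ {\rm survives}}g(b)\,t(\gamma_\tau(b))=\sum_bg(b).$$
Here $b$ runs through the basis of the tensor product of the cohomologies of the blocks marked by $\tau$, and the identity holds for every choice of the integers $a$ in Lem.\ \ref{lem:marked}.
\end{lem}
\begin{proof}
We construct $t$ as a product over the archimedean places. Outside $\Sigma$ the marked blocks are fixed, and the sum of $g(b)$ over the survivors is positive. So a constant will do.

Let $v\in\Sigma$. We use the functions $t_H(\gamma)=\exp\gamma(H)$, with $H\in\fd_v\otimes\C$. For these the left-hand side is a product over the marked blocks. Let $w_a>0$ be the sum of $g(b)$ over the basis for the block $U(a,n-a)$. Let $\mathsf e_i$ denote the $i$-th elementary symmetric polynomial.

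\emph{Cases {\rm(U)} and {\rm(Sp)}.} After removing a constant factor on each block, we may take $g(\epsilon_I)=\prod_{i\in I}T^{2i-n+1}$. Then $w_a=w_{n-a}$, and we can write
$$\sum_{a=d}^{n-d}w_az^{a-d}=w_d\prod_{i=d}^{n-1-d}(1+y_iz),\qquad y_{n-1-i}=y_i^{-1},\quad y_i\neq-1.$$
Choose $H$ with $H_{n-2d}=0$ and $T^{2i-n+1}\exp H_{n,i}=y_i$ for $d\leq i\leq n-1-d$. By Lem.\ \ref{lem:blocks} (1), the block $U(a,n-a)$ contributes $C\,\mathsf e_{a-d}(y)=Cw_a/w_d$, where $C\neq0$ does not depend on $a$. The block $Sp_{n-1}(\R)$, if present, contributes a non-zero multiple of $\prod_{(n-1)/2<i<n-1}(1+y_i)$, which is not zero. So a constant multiple of $t_H$ has the required property.

\emph{Case {\rm(O)}, $n=2m+1$.} All marked blocks are unitary, and $\sum_{a=0}^nw_az^a=g_{m+1}(z)g_m(z)$. Since $g_m$ divides $1+z^n$, there are $y_i\in\C^*$ with
$$\sum_{a=1}^{n-1}w_az^a=g_{m+1}(z)g_m(z)-1-z^n=w_1\,z\,g_m(z)\prod_{i=1}^{m-1}(1+y_iz).$$
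Choose $H$ with $H_{m-1}=0$ and $g_{m+1,i}\exp H_{m+1,i}=y_i$ for $1\leq i\leq m-1$. By Lem.\ \ref{lem:blocks} (3), the block $U(a,n-a)$ contributes $Cw_a$, with $C\neq0$ independent of $a$. Again a multiple of $t_H$ works.

\emph{Case {\rm(O)}, $n=2m$.} The polynomial
$$R(z)=\sum_{a=1}^{n-1}w_az^{a-1}=\big(g_m(z)^2-1-z^{2m}\big)/z$$
is palindromic, and $R(1)>0$. Also $R(-1)\neq0$, because $g_m(-1)$ lies in a cyclotomic field of odd conductor, which does not contain $\sqrt2$. Hence
\begin{equation}\label{eq:factor}
R(z)=w_1\prod_{i=1}^{m-1}(1+y_iz)(1+y_i^{-1}z),\qquad y_i\neq y_i^{-1}.
\end{equation}
We look for $\alpha_i=\exp H_{m,i}$ and $\beta_j=\exp H_{m-1,j}$ with
$$g_{m,i}\,\frac{\alpha_i}{\beta_{i-1}}=y_i\quad(1\leq i\leq m-1),\qquad g_{m,j}\,\frac{\alpha_j}{\beta_j}=y_{m-1-j}^{-1}\quad(0\leq j\leq m-2).$$
These equations determine the sequence $\alpha_0,\beta_0,\alpha_1,\dots,\beta_{m-2},\alpha_{m-1}$ once we set its middle term equal to $1$. They are invariant under reversing the sequence and inverting its terms. So $\prod_i\alpha_i=\prod_j\beta_j=1$, and there is such an $H=H(y)$ in $\fd_v\otimes\C$.

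By Lem.\ \ref{lem:blocks} (3) and \eqref{eq:factor}, the block $U(a,n-a)$ contributes $C(y)w_a/w_1$, where $C(y)=g_{m,0}\alpha_0\neq0$. This settles the case of even $r$.

If $r$ is odd, the block $SO(2a,2m+1-2a)$ contributes $C(y)\,\mathsf e_{a-1}(y)$, where $1\leq a\leq m$. In \eqref{eq:factor} we may replace any of the $y_i$ by their inverses. The resulting polynomials $\prod_i(1+y_i^{\pm1}z)$ span all polynomials of degree less than $m$, because $1+y_iz$ and $1+y_i^{-1}z$ are linearly independent. So the corresponding vectors $(\mathsf e_{a-1}(y))_a$ span $\C^m$. A suitable linear combination of the functions $t_{H(y)}$ therefore gives the required value for all $a$ simultaneously.
\end{proof}

\subsection{}
We may now prove the results stated in the introduction. Let $H^q_{cusp}(G,E_\mu)$ be the $(\fg,K)$-cohomology of the space of cusp forms of all levels, with coefficients in $E_\mu$. It is a semisimple admissible $G(\A_f)$-module.

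\begin{thm}\label{thm:main}
Let $G$ be of type {\rm(U)}, {\rm(Sp)} or {\rm(O)}, let $\Pi_f$ be an irreducible admissible representation of $G(\A_f)$, and let $\sigma\in\Aut(\C)$.
\begin{enumerate}
\item $\Pi_f$ occurs in $H^*_{cusp}(G,E_\mu)$ if and only if ${}^\sigma\Pi_f$ occurs in $H^*_{cusp}(G,{}^\sigma\!E_\mu)$.
\item In cases {\rm(U)} and {\rm(Sp)}, the multiplicity of $\Pi_f$ in $H^q_{cusp}(G,E_\mu)$ equals the multiplicity of ${}^\sigma\Pi_f$ in $H^q_{cusp}(G,{}^\sigma\!E_\mu)$ for every $q$.
\end{enumerate}
\end{thm}
\begin{proof}
Take $K_f$ with $\Pi_f^{K_f}\neq0$, take $g$ as in Section \ref{sect:g}, and take $t_\tau$ as in Lem.\ \ref{lem:t}. Since $\tau$ and ${}^\sigma\tau$ have the same $(r,d,n)$, we have $t_{{}^\sigma\tau}=t_\tau$.

Fix $\iota=(\fc,\pi)$. The polynomial $\mathsf P_\iota$ involves only those $u_\tau$ for which $N_{\iota,\tau}\neq M_\iota$. By Lem.\ \ref{lem:marked} these $\tau$ mark disjoint sets of blocks, and $t_\tau(b)$ depends only on the tensor factors of $b$ in the blocks marked by $\tau$. So Lem.\ \ref{lem:t} gives
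$$\sum_{b\in B_\iota}g(b)\prod_{\tau\in S}t_\tau(b)=w(\pi)$$
for every set $S$ of such $\tau$. Expanding $\mathsf P_\iota$ into monomials, we see that $\iota$ contributes $w(\pi)\,\mathsf P_\iota(1,\dots,1)$ to \eqref{eq:invariant}.

By Cor.\ \ref{cor:detect}, $\mathsf P_\iota(1,\dots,1)$ is the dimension of the cuspidal part of $M_\iota$. So \eqref{eq:invariant} equals
$$\sum_\pi m_{cusp}(\pi\otimes\Pi_f)\,w(\pi),$$
where $\pi$ runs through the irreducible unitary $(\fg,K)$-modules with $H^*(\pi)\neq0$, and $m_{cusp}$ is the multiplicity in the space of cusp forms. By Prop.\ \ref{prop:invariant} this sum does not change under $\sigma$.

Since $w(\pi)>0$, we obtain (1). In cases (U) and (Sp) the sum is
$$\sum_q\dim\Hom_{G(\A_f)}\big(\Pi_f,H^q_{cusp}(G,E_\mu)\big)\,T^q.$$
As $T>0$ is arbitrary, we obtain (2).
\end{proof}

\begin{cor}\label{cor:hecke}
Let $G$ be of type {\rm(U)} or {\rm(Sp)}. The characteristic polynomial of a $\Q$-valued Hecke operator of level $K_f$ on $H^q_{cusp}(G,E_\mu)^{K_f}$ has coefficients in the rationality field $\Q(E_\mu)$. For trivial coefficients it lies in $\Q[z]$.
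\end{cor}
\begin{proof}
By Thm.\ \ref{thm:main} (2), the polynomial is fixed by every $\sigma$ with ${}^\sigma\!E_\mu\cong E_\mu$.
\end{proof}

\begin{rem}\label{rem:limits}
For an even orthogonal group, one $\tau$ can mark a block $SO(2a,2b)$ together with unitary blocks of odd size. For a quaternionic group, $\tau$ can have $d=2$. Either situation imposes conditions on the polynomials $g_m$ beyond the divisibility used in Lem.\ \ref{lem:t}, and we have not been able to satisfy all of them at once. We expect Thm.\ \ref{thm:main} to hold for every connected reductive group, but we have no proof.
\end{rem}

\end{document}
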